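\documentclass[11pt]{article}
\usepackage{algorithm,algpseudocode,amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{fact}{Fact}
\newtheorem{definition}{Definition}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\Mem}{\mathrm{Mem}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\decoy}{\textsc{DecoyRAM}}

\title{Tight Bounds for Breach-Resistant Oblivious RAM}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
An oblivious RAM hides a client's accesses to an outsourced array of $n$ entries. If the adversary watches the server at all times, the optimal overhead is $\Theta(\log n)$. We study an adversary who breaches the server $s$ times, copies its memory each time, and watches one operation. Constant overhead was known for one breach, a logarithmic lower bound has been stated for three, and the case of two was open.

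We determine the optimal overhead for every constant $s$, for entries of at least $\log^2 n$ words and a client that stores $n^\gamma$ entries, $0<\gamma<1$. It is
\[
\Theta\big((\log n)^{2m/(2m+1)}\big),\qquad m=\lfloor (s-1)/2\rfloor .
\]
Two breaches thus cost $\Theta(1)$, and three or four cost $\Theta(\log^{2/3}n)$. In particular, the logarithmic bound for three breaches does not hold for arbitrary schemes. Our constructions avoid it by returning memory cells to values they held earlier. This is necessary: if the adversary can tell which cells changed between breaches, then two breaches already force overhead $\Omega(\log n)$.
\end{abstract}

\section{Introduction}
Encryption hides what a client stores on a server, but it does not hide which entries the client uses. Oblivious RAM (ORAM)~\cite{GO96} hides both. Its cost is measured by its \emph{overhead}, the factor by which it increases the amount of data read and written.

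The usual definition assumes a \emph{persistent} adversary, who sees every access to the server. This is the right model for a client who distrusts the server's operator. It is also expensive, since overhead $\Theta(\log n)$ is both necessary~\cite{LN18} and sufficient~\cite{AKL+20} for an array of $n$ entries.

A client may instead trust the operator and worry about a break-in. Du, Genkin, and Grubbs~\cite{DGG22} considered a single breach that lasts for $\ell$ operations and obtained overhead $O(\log \ell)$, which is constant for short breaches. Their guarantee does not cover an intruder who returns and compares the memory with an earlier copy.

Persiano and Yeo~\cite{PY23} therefore introduced \emph{$(s,\ell)$-snapshot} adversaries, who breach the server $s$ times and watch $\ell$ operations in total. Their main result states that a $(3,1)$-snapshot adversary forces overhead $\Omega(\log n)$. These two papers leave two breaches unresolved, and they suggest that the cost jumps from constant to logarithmic at either the second or the third breach. We find the cost of $(s,1)$-snapshot security for every constant $s$ and show that it approaches $\log n$ only gradually.

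\subsection{Contributions}
Let an entry consist of $B$ words, and let the client store $n^\gamma$ entries for a constant $\gamma\in(0,1)$.
\begin{enumerate}
\item We give a perfectly secure ORAM against two breaches. Its overhead is $O(1)$ when $B\ge\log n$, and $o(\log n)$ whenever an entry has $\omega(\log n)$ bits (Section~\ref{sec:two}).
\item For $B\ge\log^2 n$, we give an ORAM against $2m+2$ breaches with overhead $O((\log n)^{2m/(2m+1)})$ (Section~\ref{sec:many}). We prove a matching lower bound against $2m+1$ breaches, for every $B$ and with no restriction on how data is encoded (Section~\ref{sec:lb}).
\item We show that two breaches force overhead $\Omega(\log n)$ when overwrites are visible. This covers every scheme that never returns a cell to an earlier value (Section~\ref{sec:visible}).
\end{enumerate}

The second contribution conflicts with the statement in~\cite{PY23}, so we explain where the savings come from. The natural route to a logarithmic bound splits the past into $\Theta(\log n)$ epochs. For one epoch, the adversary copies the memory at both ends. It then counts the probed cells whose contents differ in the two copies and still agree with the second. Security forces every operation to probe such cells for each epoch, and one would like to add up these counts. However, a cell that alternates between two values can be counted in half of all the epochs. Our schemes plant such cells on purpose. Thus, when breaches reveal only memory contents, a logarithmic bound for all entry sizes needs an extra hypothesis. The third contribution supplies one, and shows that under it the third breach is not needed.

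Our costs are amortized, and our lower bounds assume distinguishing advantage at most $1/\log n$, which includes the standard requirement of negligible advantage. We do not determine the optimal overhead for short entries or for adversaries who watch several operations.

\subsection{Related Work}
The closest works are~\cite{DGG22} and~\cite{PY23}; Figure~\ref{fig} compares them with ours. Adversaries who copy the memory but watch no operation appear in write-only ORAM~\cite{BMNO14,RACM17} and breach-resistant structured encryption~\cite{AKM19}. There, reading a cell leaves no trace. The difficulty in our setting is that a watched read, together with old copies of the memory, reveals the age of the cell being read.

Our constructions merge tables on a fixed schedule, as in~\cite{BS80,GO96}. They hide ages using distributions that agree on every small set of coordinates, a notion studied by Bogdanov, Ishai, Viola, and Williamson~\cite{BIVW16} as bounded indistinguishability. Our lower bounds use the information transfer method of P\u{a}tra\c{s}cu and Demaine~\cite{PD06}, which Larsen and Nielsen~\cite{LN18} brought to ORAM. Classifying probed cells by age goes back to Fredman and Saks~\cite{FS89}, and we take the idea of testing ages with snapshots from~\cite{PY23}.

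The exponent in our bounds comes from ordered search. Farhi, Goldstone, Gutmann, and Sipser~\cite{FGGS99} showed that one quantum query locates an item among $L$ sorted positions with probability $\Omega(\log^2L/L)$. They also showed that $m$ queries of a translation-invariant algorithm succeed with probability $O(\log^{2m}L/L)$. The tests in Lemma~\ref{lem:tests} are a polynomial form of their one-query algorithm and their method of iterating a search. Everything in this paper is classical.

\begin{figure}[h]
\centering
\renewcommand{\arraystretch}{1.4}
\begin{tabular}{|c|c|c|}\hline
Adversary & Previous Work & This Work\\\hline
1 breach & $O(1)$ \cite{DGG22} & --\\\hline
2 breaches & $O(\log n)$ & $\Theta(1)$\\\hline
3 or 4 breaches & $\Omega(\log n)$ stated in \cite{PY23} & $\Theta(\log^{2/3}n)$\\\hline
$2m+1$ or $2m+2$ breaches, $m\ge1$ & $\Omega(\log n)$ stated in \cite{PY23} & $\Theta((\log n)^{2m/(2m+1)})$\\\hline
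2 breaches, visible overwrites & $O(\log n)$ & $\Omega(\log n)$\\\hline
Persistent & $\Theta(\log n)$ \cite{LN18,AKL+20} & --\\\hline
\end{tabular}
\caption{Overhead for entries of at least $\log^2n$ words and a client that stores $n^\gamma$ entries. Except in the last row, the adversary watches one operation.\label{fig}}
\end{figure}

\section{Preliminaries}
Logarithms are base two, and $n$ is sufficiently large. Hidden constants may depend on the fixed parameters $s$ and $\gamma\in(0,1)$ and on the degrees of the polynomials below.

\subsection{RAM Schemes}
We use the cell-probe model of~\cite{LN18}. The array has $n$ entries of $b$ bits, initially zero. The server has cells of $w$ bits with $O(w)$-bit addresses, also initially zero. We assume that $\log n\le w\le b\le\mathrm{poly}(n)$ and that $B=b/w$ is an integer. A \emph{probe} reads or writes one cell. The client has $n^\gamma b$ bits of private memory and a private random oracle. In our constructions the oracle supplies independent pads, matrices, and permutations. As usual, replacing it by pseudorandom functions gives computational security.

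An \emph{operation} $(i,f)$ returns entry $i$ and replaces it with its image under $f$. Reads and writes are special cases, and our lower bounds use only these. Operations arrive online, in sequences of length $N$ with $n\le N\le\mathrm{poly}(n)$. A set-up step may precede the first operation. We write $\Mem_t$ for the server's memory at \emph{time $t$}, meaning just after operation $t$, or just after set-up if $t=0$.

\begin{definition}
A \emph{RAM scheme} answers each operation of each sequence correctly with probability at least $2/3$. It has \emph{overhead} $q$ if on every sequence of length $N$ it makes at most $qBN$ probes in expectation, including set-up.
\end{definition}

Since the array does not fit in the client's memory, every scheme has overhead $\Omega(1)$.

\subsection{Breaches}
The \emph{transcript} of an operation lists the address, type, and value of each of its probes, in order. The next definition describes a $(s,1)$-snapshot adversary.

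\begin{definition}
Given times $t_1,\dots,t_{s-1}$ and $T$, in any order, the \emph{view} consists of $\Mem_{t_1},\dots,\Mem_{t_{s-1}}$, $\Mem_{T-1}$, and the transcript of operation $T$. A scheme is \emph{$\delta$-secure against $s$ breaches} if, for all such times and all pairs of equally long sequences, the probabilities with which any test accepts the two views differ by at most $\delta$. It is \emph{perfectly secure} if $\delta=0$.
\end{definition}

Note that the view also determines $\Mem_T$. Our lower bounds use only tests that run in polynomial time given random access to the view, so they apply to computational security as well.

\subsection{Standard Tools}
We use two known results. In both, every write is encrypted with a fresh pad from the oracle.

\begin{fact}[Recursive Path ORAM~\cite{SDS+18}]\label{fact:path}
There is a scheme for $n$ entries of $O(\log n)$ bits with $O(\log^2n)$ amortized probes per operation and $\mathrm{polylog}(n)$ words of client memory. With probability $1-n^{-\omega(1)}$ all its answers are correct, and the complete transcripts of any two equally long sequences have total variation distance $n^{-\omega(1)}$.
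\end{fact}

\begin{fact}[Oblivious sorting~\cite{GM11}]\label{fact:sort}
A client that holds $n^{\gamma/2}$ records can sort $O(n)$ records on the server using $O(n)$ record reads and writes, at positions that do not depend on the data.
\end{fact}

\section{Oblivious RAM from Covers}
We first reduce the construction of an ORAM to a question about random sign matrices. Suppose that the data lies in $L$ tables, written one after another into empty memory. Record the state of a cell after each table is written, using $-1$ for empty and $+1$ for full. A cell of the $j$th table then has history $z^j\in\{\pm1\}^L$, where
\[
z^j_a=+1\quad\text{if and only if}\quad a\ge j.
\]
A lookup must read cells with history $z^j$ without revealing $j$. We will mix them with decoy cells whose histories are the other rows of a matrix.

\begin{definition}
Random matrices $X^1,\dots,X^L\in\{\pm1\}^{K\times L}$ are \emph{$d$-wise indistinguishable} if, for every set $S$ of at most $d$ columns, the distribution of $X^j$ restricted to $S$ does not depend on $j$. They form a \emph{$(d,L,K,\eta)$-cover} if in addition each $X^j$ has at least $B+1$ rows equal to $z^j$ with probability at least $1-\eta$.
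\end{definition}

For now, assume that each operation comes with a \emph{hint}: the time of the previous operation on the same index, or $0$ if there is none. Section~\ref{sec:upper} shows how to supply hints.

\begin{lemma}\label{lem:compiler}
Let $r\ge2$ be an integer, let $H=\lceil\log_rn\rceil$, and suppose that a $(d,L,K,\eta)$-cover exists with $Hr\le L\le n^{\gamma/4}$. Then, given hints, there is a scheme that is perfectly secure against $d+1$ breaches. It makes $O(K+HB)$ amortized probes per operation and uses $O(n(K+HB))$ server cells and $O(n^{\gamma/2}(b+K))$ client bits. All $N$ answers are correct with probability at least $1-N\eta$.
\end{lemma}

We describe the scheme, \decoy, and then prove the lemma.

\paragraph{Tables.} Round $n$ up to a power of two, and let $c\in[n^{\gamma/2},2n^{\gamma/2})$ be a power of two. Split the operations into \emph{phases} of length $n$, and each phase into \emph{periods} $1,\dots,n/c$ of length $c$. Every operation produces a \emph{record} of $B+1$ words, containing its index and the new value of that entry. The client buffers the records of the current period.

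Within a phase, table $0$ lists the records of all $n$ entries as of the start of the phase, in index order. For $1\le e<n/c$, let $r^\nu$ be the largest power of $r$ dividing $e$, and put $p(e)=e-r^\nu$. Table $e$ is written by the last operation of period $e$ and lists the records of periods $p(e)+1,\dots,e$ in time order. Tables with the same $\nu$ are disjoint, so each record enters at most $H$ of them.

The \emph{live} tables of period $e$ are $e-1,\,p(e-1),\,p(p(e-1)),\dots,0$. List them as $0=e_1<\dots<e_\lambda=e-1$. Applying $p$ decrements the lowest nonzero digit in base $r$. Hence $\lambda\le1+H(r-1)\le L$, and $p(e)$ is live in period $e$. Apart from table $0$, the live tables partition the records of periods $1,\dots,e-1$. The hint therefore locates the newest record of the requested index, either in the buffer or at a known position in a live table. We call this record the \emph{target}.

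\paragraph{Cells.} A phase has one \emph{virtual cell} for each word of each table. It also has a virtual cell $(e,j,k)$, called a \emph{decoy}, for each period $e$, each $j\in[L]$, and each $k\in[K]$. A uniformly random bijection maps the virtual cells onto a region of the server's memory. Phases alternate between two regions and use independent randomness.

Each virtual cell has its own uniform $w$-bit pad. At any time it is either \emph{empty} and contains zero, or \emph{full} and contains the XOR of its pad and its data word. The data word of a decoy is zero, so a decoy that is emptied and refilled returns to its earlier value. We regard a virtual cell as empty outside its phase.

For every $e$ and $j$, let $X^{e,j}$ be an independent copy of $X^j$. Writing table $e$ is always followed by the procedure $\textsc{Update}(e)$. For each period $e'$ in which table $e$ is live, say as the $a$th live table, this procedure writes all decoys $(e',j,k)$ in a fixed order. It makes $(e',j,k)$ full if $e=e'-1$ or $X^{e',j}_{k,a}=+1$, and empty otherwise. Set-up writes the first table $0$ and runs $\textsc{Update}(0)$.

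\begin{algorithm}[h]
\caption{One operation of \decoy\ in period $e$}
\begin{algorithmic}
\If{the operation is not the last of its period}
  \State Let $e_j$ be the table containing the target, with $j=1$ if the target is buffered
  \For{$k=1,\dots,K$}
    \If{the target is not buffered and $k$ is the $u$th row of $X^{e,j}$ equal to $z^j$, $u\le B+1$}
      \State Read word $u$ of the target
    \Else
      \State Read decoy $(e,j,k)$
    \EndIf
  \EndFor
  \State Add the new record to the buffer
\ElsIf{$e<n/c$}
  \State Read one record from each live table $e_a\le p(e)$: the target if present, otherwise the first
  \State Copy the other live tables, the buffer, and the new record into table $e$
  \State Run $\textsc{Update}(e)$ and clear the buffer
\Else
  \State Build table $0$ of the next phase and run $\textsc{Update}(0)$ for that phase
  \State Empty all virtual cells of the old phase in a fixed order and clear the buffer
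\EndIf
\State Return the value of the target
\end{algorithmic}
\end{algorithm}

If fewer than $B+1$ rows equal $z^j$, the operation \emph{fails} and takes the target's value to be zero. To build the next table $0$, the client copies all live tables, the buffer, and the new record to a scratch area, seeing the target on the way. Using Fact~\ref{fact:sort}, it sorts these at most $2n$ records by index and time, marks the last record of each index in one scan, and sorts the marked records to the front in index order. It copies them out and then zeroes the scratch area.

\begin{proof}[Proof of Lemma~\ref{lem:compiler}]
\underline{Correctness and cost}: Each operation fails with probability at most $\eta$, and all answers are correct if none fails. In one phase, the first branch makes at most $nK$ probes. Reading single records takes $O((n/c)LB)$ probes, copying tables takes $O(nHB)$, and building table $0$ takes $O(nB)$. There are $(n/c)LK$ decoys, and \textsc{Update} writes each at most $L$ times. Since $c\ge L^2$, these costs and the size of a region are all $O(n(K+HB))$. As $N=\Omega(n)$, set-up and an incomplete last phase change only the constant. The client needs room for $O(c)$ records and one matrix.

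\underline{Security}: Fix times $t_1,\dots,t_d,T$. The \emph{profile} of a virtual cell states whether it is full at each of the times $t_1,\dots,t_d,T-1$. It also lists the positions at which the cell occurs in the transcript of operation $T$, with the type of each such probe and whether the cell is full after it.

The bijections and pads are independent of the profiles and data words. Consequently the view can be sampled from the multisets of profiles of the phases: for each phase, assign its profiles to the addresses of its region in uniformly random order, and give each an independent uniform value to hold when full. The scratch area is zero in every snapshot, and its probes use fixed addresses and fresh pads. It therefore suffices to show that the joint distribution of these multisets does not depend on the operation sequence.

Whether a virtual cell is full at a given time depends only on the schedule and the matrices. So the sequence can matter only through the probes of operation $T$. Suppose first that $T$ ends a period. In the third branch, the virtual cells probed are fixed. In the second, the only choice is which record to read from each live table $e_a\le p(e)$. All cells of such a table are full at the same times, and the operation does not otherwise probe the table. The multisets are thus the same for every choice.

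Now suppose that $T$ takes the first branch, in period $e$ and with index $j$. If row $k$ of $X^{e,j}$ is $z^j$, then decoy $(e,j,k)$ is full at exactly the same times as the cells of table $e_j$. Reading a word of the target in its place does not change the multiset. We may therefore assume that the operation reads $(e,j,1),\dots,(e,j,K)$.

At time $T-1$, all decoys of period $e$ are full. At any other time, they are all full, or all empty, or described by one common column of the matrices $X^{e,1},\dots,X^{e,L}$. Which case and which column applies depends only on the time. So the profiles depend on these matrices only through their restrictions to a fixed set of at most $d$ columns. By $d$-wise indistinguishability, the $L$ restrictions are independent and identically distributed. They are also independent of all other matrices. Exchanging the $j$th and first restrictions shows that the multisets have the same distribution as they do for $j=1$.
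\end{proof}

\section{Upper Bounds}\label{sec:upper}
It remains to construct covers and supply hints. The parameter $r$ controls a tradeoff: increasing it reduces the number $H$ of times a record is copied, but increases the number $L$ of ages to be hidden.

\subsection{Warmup: Two Breaches}\label{sec:two}
With two breaches, the adversary sees one column of the cover. We can hide any number of ages by pairing each real cell with a decoy that has the opposite history.

\begin{theorem}\label{thm:two}
There is a RAM scheme that never errs, is perfectly secure against two breaches, and has overhead
\[
O\left(1+\frac{\log n}{B\log(1+w/\log n)}\right).
\]
This is $O(1)$ if $B\ge\log n$ and $o(\log n)$ if $b=\omega(\log n)$.
\end{theorem}
\begin{proof}
Let $X^j$ consist of $B+1$ copies of $z^j$ and $B+1$ copies of $-z^j$, in uniformly random order. Each column is a uniformly random vector with equally many entries of each sign. This is a $(1,L,2B+2,0)$-cover for every $L$. Take $r=\lceil n^{\gamma/8}\rceil$ and $L=Hr$, so that $H=O(1)$. Given hints, Lemma~\ref{lem:compiler} yields $O(B)$ probes per operation.

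We supply hints recursively. Pack the $n$ times of last access into groups of $g=\lceil1+w/\log n\rceil$. The result is an array of $\lceil n/g\rceil$ entries of $O(w)$ bits, and a single operation on it retrieves a hint and stores the current time. Implement this array in the same way, and continue until at most $n^{\gamma/2}$ entries remain. The client stores those itself. There are $O(\log n/\log g)$ additional instances, each making $O(1)$ amortized probes per operation. The total client memory is $O(n^{\gamma/2}b\log n)\le n^\gamma b$.

The instances use disjoint memory and independent randomness. Each performs exactly one operation per original operation, and its operation sequence is determined by the original sequence. The view is therefore made up of independent views, each with a distribution that does not depend on the sequence. The last claim of the theorem follows from $(1+w/\log n)^B\ge1+b/\log n$.
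\end{proof}

\subsection{An Optimal Scheme for Any Constant Number of Breaches}\label{sec:many}
A third breach defeats this pairing, since two columns reveal whether the sign change of $z^j$ lies between them. We instead start from a random vector with correlations at all dyadic scales. We show that a bounded signed reweighting of this vector has the same low-order moments as the point $z^j$. Subtracting a small multiple of the reweighting then makes room for an atom at $z^j$. Below, $\chi_S(x)=\prod_{t\in S}x_t$, and we treat vectors as matrices with one row.

\begin{lemma}\label{lem:rows}
Fix $m\ge1$ and let $L=2^h$ with $h\ge1$. There are $(2m+1)$-wise indistinguishable random vectors $x^1,\dots,x^L\in\{\pm1\}^L$ with $\P[x^j=z^j]=\Omega(h^{-2m})$ for every $j$.
\end{lemma}
\begin{proof}
Let $\mathcal P_0$ be the partition of $[L]$ into singletons. For $1\le u\le h$, let $\mathcal P_u$ be its partition into consecutive intervals of length $2^{u-1}$. Sample $\omega=(u,\xi)$ by choosing $u\in\{0,\dots,h\}$ uniformly and then choosing $\xi\in\{\pm1\}^L$ with one independent uniform sign for each part of $\mathcal P_u$.

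Fix $j$. Let $D_0=\{j\}$, and for $u\ge1$ let $D_u\in\mathcal P_u$ be the dyadic sibling of the part containing $j$. These sets partition $[L]$, and $z^j$ is constant on each. Define $\varphi_j(\omega)=z^j_t\xi_t$ for any $t\in D_u$; the choice of $t$ does not matter. Given $u$, the product $\varphi_j(\omega)\xi_t$ equals $z^j_t$ for $t\in D_u$ and has mean zero for $t\notin D_u$. Thus
\begin{equation}\label{eq:phi}
\E[\varphi_j(\omega)]=0\qquad\text{and}\qquad\E[\varphi_j(\omega)\xi_t]=\frac{z^j_t}{h+1}\quad\text{for all }t\in[L].
\end{equation}

Put $d=2m$, and let $\theta$ be uniform on $\{1/(d+1),2/(d+1),\dots,1\}$. Vandermonde matrices are invertible, so there are functions $\psi_0,\dots,\psi_d$, depending only on $d$, with $\E[\psi_a(\theta)\theta^{a'}]=\mathbf 1[a=a']$ for $0\le a,a'\le d$. Independently of $\theta$, draw independent copies $\omega_i=(u_i,\xi^{(i)})$ of $\omega$ for $i\in[d]$. Given these variables, let $x\in\{\pm1\}^L$ have independent coordinates with means $\frac\theta d\sum_{i=1}^d\xi^{(i)}_t$. The distribution of $x$ does not involve $j$. Define
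\[
F_j=\sum_{a=0}^d\psi_a(\theta)\frac{(d(h+1))^a}{a!}\prod_{i=1}^a\varphi_j(\omega_i).
\]
Then $|F_j|\le M$ for some $M=O(h^d)$ that does not depend on $j$.

Let $|S|=a\le d$. The conditional mean of $\chi_S(x)$ is $\theta^a$ times a function of the $\omega_i$, so averaging over $\theta$ removes all terms of $F_j$ but the $a$th. Expanding the product gives
\[
\E[F_j\chi_S(x)]=\frac{(h+1)^a}{a!}\sum_{g\colon S\to[d]}\E\left[\prod_{i=1}^a\varphi_j(\omega_i)\prod_{t\in S}\xi^{(g(t))}_t\right].
\]
By~\eqref{eq:phi}, a summand vanishes unless the image of $g$ contains $[a]$, that is, unless $g$ is a bijection onto $[a]$. Each of these $a!$ summands equals $\chi_S(z^j)/(h+1)^a$. Hence
\begin{equation}\label{eq:moments}
\E[F_j\chi_S(x)]=\chi_S(z^j)\qquad\text{for all }|S|\le d.
\end{equation}

Now define
\[
\mu_j(y)=\frac{\mathbf 1[y=z^j]}M+\E\left[\left(1-\frac{F_j}M\right)\mathbf 1[x=y]\right].
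\]
This is nonnegative, and~\eqref{eq:moments} gives $\sum_y\mu_j(y)\chi_S(y)=\E[\chi_S(x)]$ for $|S|\le d$. In particular, taking $S=\emptyset$ shows that $\mu_j$ is a probability distribution.

Let $x^j$ be a sample from $\mu_j$ multiplied by one independent uniform sign. This preserves even moments and makes odd moments zero. So $\E[\chi_S(x^j)]$ does not depend on $j$ for $|S|\le2m+1$, and these moments determine the distribution of any $2m+1$ coordinates. Finally, $\P[x^j=z^j]\ge1/(2M)$.
\end{proof}

Lookups now have overhead about $(\log L)^{2m}$, and copying has overhead about $\log n/\log L$. Balancing the two gives our main upper bound.

\begin{theorem}\label{thm:upper}
Fix $m\ge1$ and let $B\ge\log^2n$. There is a RAM scheme with overhead $O((\log n)^{2m/(2m+1)})$ that is $n^{-\omega(1)}$-secure against $2m+2$ breaches. All its answers are correct with probability $1-n^{-\omega(1)}$.
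\end{theorem}
\begin{proof}
Set $\log r=\lceil(\log n)^{1/(2m+1)}\rceil$, and let $L$ be the power of two in $[Hr,2Hr)$. Then $L\le n^{\gamma/4}$, and both $H$ and $(\log L)^{2m}$ are $O((\log n)^{2m/(2m+1)})$.

Let $\alpha=\Omega((\log L)^{-2m})$ be the lower bound on $\P[x^j=z^j]$ from Lemma~\ref{lem:rows}. Let the rows of $X^j$ be $K=\lceil2(B+1)/\alpha\rceil$ independent copies of $x^j$. These matrices are $(2m+1)$-wise indistinguishable. The number of rows equal to $z^j$ is binomial with mean at least $2(B+1)$. By a Chernoff bound, we obtain a $(2m+1,L,K,\eta)$-cover with $\eta=e^{-B/4}=n^{-\omega(1)}$.

Apply Lemma~\ref{lem:compiler}, and keep the hints in an independent instance of the scheme from Fact~\ref{fact:path}. The amortized number of probes is $O(K+HB+\log^2n)$, which gives the stated overhead. Replacing the retrieved hints by the true ones changes the execution with probability $n^{-\omega(1)}$. After this replacement the two components are independent, so their correctness and security guarantees combine.
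\end{proof}

\section{Lower Bounds}
Both lower bounds start by showing that an efficient scheme must read cells whose histories reveal the age of the requested entry. They differ in the tests used to detect these cells.

Fix a scheme with overhead $q\ge1$ that is $\delta$-secure against at least one breach, where $\delta\le1/\log n$. Fix an integer $2\le L\le n^{o(1)}$. We work under the assumption
\begin{equation}\label{eq:small}
q\log L\le\kappa\log n,
\end{equation}
where $\kappa\le1/2000$ is a small positive constant chosen below.

Let $W$ be the random sequence of $n$ operations in which operation $i$ writes an independent uniform value $v_i$ to entry $i$. Let $\cH$ be the set of integers $h$ with $n^{(1+\gamma)/2}\le L^h\le n/(2L)$, so that $|\cH|=\Theta(\log n/\log L)$. For $T\in(n/2,n]$ and $h\in\cH$, split the $L^{h+1}$ operations just before $T$ into consecutive intervals $I_{h,1},\dots,I_{h,L}$ of length $L^h$. For such an interval $I$ with last operation $t$, call a cell \emph{transferred} if it is probed both during $I$ and during $(t,T-1]$. Let $\rho(I)$ be the expected number of transferred cells under $W$, divided by $B|I|$.

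\begin{lemma}\label{lem:time}
There is a $T\in(n/2,n]$ such that operation $T$ of $W$ makes at most $8qB$ probes in expectation and $\sum_{h\in\cH}\frac1L\sum_{j=1}^L\rho(I_{h,j})\le8q$.
\end{lemma}
\begin{proof}
Charge a transferred cell to its last probe in $I$ and its next probe after that. Consider two consecutive probes to one cell, made in operations $a$ and $a+g$ with $g\ge1$. This pair is charged for $I_{h,j}$ only if $g<L^{h+1}$ and the last operation $t$ of $I_{h,j}$ satisfies $a\le t<a+\min(g,L^h)$. For fixed $h$ and $j$, the value of $t$ determines $T$. Dividing by $L^h$, averaging over $j$, and summing over $T$ and $h$, the total charge to the pair is at most
\[
\sum_{h\colon g<L^{h+1}}\min(g/L^h,1)\le3.
\]
The expected number of pairs is at most $qBn$. So the sum in the lemma, added over all $T$, is at most $3qn$. The expected number of probes in operation $T$, divided by $B$ and added over all $T$, is at most $qn$. There are at least $n/2$ choices of $T$, and for one of them the two quantities total at most $8q$.
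\end{proof}

Fix this $T$, and let $Q=\lceil96qB\rceil\le97qB$. The \emph{sampled cell} is the $u$th distinct cell probed by operation $T$, for a uniform $u\in[Q]$. It may fail to exist. Let $W_I$ be obtained from $W$ by replacing operation $T$ with a read of a uniformly random index in $I$. The two sequences have the same execution through time $T-1$. By averaging over pairs of fixed sequences, security also applies to $W$ and $W_I$.

\begin{lemma}\label{lem:new}
Let $I=I_{h,j}$ have last operation $t$, and let $A$ be a set of fewer than $L$ times, all smaller than $\min I$. Call a cell \emph{new} if it is not probed during $(t,T-1]$ and its content at time $T-1$ differs from its content at each time in $A$. Then, for a constant $C$ that does not depend on $\kappa$,
\[
\P_{W_I}[\text{the sampled cell exists and is new}]\ge\frac BQ\left(\frac13-C\rho(I)\right).
\]
\end{lemma}
\begin{proof}
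Write $\beta$ for this probability. Call $i\in I$ \emph{bad} if a read of $i$, performed as operation $T$, errs or makes more than $Q$ probes. Under $W$, operation $T$ exceeds $Q$ probes with probability at most $1/12$. The number of probes is part of the view, so each $i$ is bad with probability at most $1/3+1/12+\delta\le1/2$.

We encode $(v_i)_{i\in I}$ for a decoder who knows the oracle and all the other values. This decoder can compute $\Mem_a$ for every $a<\min I$.

First send the client's memory at time $t$, and the address and time-$t$ content of each transferred cell. With continuation flags, the list takes at most $Cw$ bits per cell and one final bit. Any other cell probed during $(t,T-1]$ was untouched during $I$. The decoder can thus simulate $(t,T-1]$. It learns the client's memory at time $T-1$ and the contents at that time of all cells probed during $(t,T-1]$.

Next, for each $i\in I$, send a bit saying whether $i$ is bad, followed by $v_i$ if it is. Otherwise, go through the distinct cells probed by the read of $i$, in order, skipping those probed during $(t,T-1]$. For each, send a label naming a time in $A$ at which the cell had the same content, or send the label ``new'' and the content. A label takes $\lceil\log L\rceil\le2\log L$ bits. The decoder simulates the read, obtains $v_i$, and rewinds to time $T-1$.

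Given the decoder's knowledge, this code is prefix-free. Its expected length is therefore at least the entropy $|I|b$, which gives
\[
|I|b\le n^\gamma b+1+C\rho(I)|I|b+|I|\left(1+\frac b2+2Q\log L+wQ\beta\right).
\]
We have $|I|\ge n^{(1+\gamma)/2}$ and $b\ge w\ge\log n$, and~\eqref{eq:small} gives $2Q\log L\le194\kappa b\le b/10$. Dividing by $|I|b$ yields $Q\beta/B\ge2/5-o(1)-C\rho(I)$.
\end{proof}

By Lemma~\ref{lem:time} and~\eqref{eq:small}, the average of $\rho(I_{h,j})$ is at most $8q/|\cH|=O(\kappa)$. We now choose $\kappa$ small enough that
\begin{equation}\label{eq:avg}
\frac1{|\cH|L}\sum_{h\in\cH}\sum_{j=1}^L\rho(I_{h,j})\le\frac1{24C}.
\end{equation}

\subsection{Lower Bound for General Schemes}\label{sec:lb}
A general scheme may give its cells arbitrary histories. We need tests that each inspect few coordinates and accept one history $z^j$, such that no single history does well on many of them.

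\begin{lemma}\label{lem:tests}
Let $L=\Lambda^m$ for integers $\Lambda\ge2$ and $m\ge1$. There are nonnegative functions $f_1,\dots,f_L$ on $\{\pm1\}^L$, each a convex combination of functions $\pm\chi_S$ with $|S|\le2m$, such that $f_j(z^j)=1$ and
\[
\frac1L\sum_{j=1}^Lf_j(x)\le\left(\frac\pi{\ln\Lambda}\right)^{2m}\qquad\text{for every }x.
\]
\end{lemma}
\begin{proof}
For $a\in[\Lambda]$ and $y\in\{\pm1\}^\Lambda$, define
\[
g_a(y)=\frac1{Z_a}\sum_{t=1}^\Lambda\frac{y_t}{t-a+1/2},\qquad Z_a=\sum_{t=1}^\Lambda\frac1{|t-a+1/2|}.
\]
Then $g_a$ is a convex combination of the functions $\pm y_t$. It equals $1$ when $y_t=+1$ exactly for $t\ge a$. The $u$th smallest denominator in $Z_a$ is at most $u$, so $Z_a\ge\ln\Lambda$.

For every integer $u$, we have $1/(u+1/2)=-\mathrm i\pi\int_0^1e^{2\pi\mathrm i(u+1/2)\theta}\,d\theta$. Hence $Z_ag_a(y)$ is the $a$th Fourier coefficient of the function $-\mathrm i\pi e^{\pi\mathrm i\theta}\sum_ty_te^{2\pi\mathrm it\theta}$ on $[0,1]$, whose squared $L^2$ norm is $\pi^2\Lambda$. Bessel's inequality gives
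\begin{equation}\label{eq:bessel}
\frac1\Lambda\sum_{a=1}^\Lambda g_a(y)^2\le\frac{\pi^2}{\ln^2\Lambda}.
\end{equation}

Identify $[L]$ with $[\Lambda]^m$ in lexicographic order. For $j=(j_1,\dots,j_m)$ and $i\in[m]$, let $y^{(i)}\in\{\pm1\}^\Lambda$ have coordinates $y^{(i)}_t=x_{(j_1,\dots,j_{i-1},t,\Lambda,\dots,\Lambda)}$. Define
\[
f_j(x)=\prod_{i=1}^mg_{j_i}(y^{(i)})^2.
\]
This is nonnegative and is a convex combination of the required kind. If $x=z^j$, then $y^{(i)}_t=+1$ exactly for $t\ge j_i$, so $f_j(x)=1$. Finally, for fixed $x$ the vector $y^{(i)}$ depends only on $j_1,\dots,j_{i-1}$. Averaging over $j_m,j_{m-1},\dots,j_1$ in that order and applying~\eqref{eq:bessel} each time proves the bound.
\end{proof}

\begin{theorem}\label{thm:lower}
Fix $m\ge1$ and let $\delta\le1/\log n$. Every RAM scheme that is $\delta$-secure against $2m+1$ breaches has overhead $\Omega((\log n)^{2m/(2m+1)})$.
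\end{theorem}
\begin{proof}
Set $\log\Lambda=\lceil(\log n)^{1/(2m+1)}\rceil$ and $L=\Lambda^m$. If~\eqref{eq:small} fails, we are done. Otherwise, by~\eqref{eq:avg}, there is an $h$ for which $\rho(I_{h,j})$ averages at most $1/(24C)$ over $j$. Write $I_j=I_{h,j}$, and let $t_j$ be its last operation.

Define $x\in\{\pm1\}^L$ by setting $x_a=+1$ exactly when the sampled cell exists and has the same content at times $t_a$ and $T-1$. Apply Lemma~\ref{lem:new} to $I_j$ with $A=\{t_1,\dots,t_{j-1}\}$. If the sampled cell is new, then $x=z^j$. Since $f_j\ge0$ and $f_j(z^j)=1$,
\[
\frac1L\sum_j\E_{W_{I_j}}[f_j(x)]\ge\frac1L\sum_j\P_{W_{I_j}}[x=z^j]\ge\frac B{4Q}\ge\frac1{400q}.
\]

For $|S|\le2m$, a test can compute $\chi_S(x)$ from breaches at the times $(t_a)_{a\in S}$ and one more breach that watches operation $T$. Its expectations under $W_{I_j}$ and $W$ therefore differ by at most $2\delta$. By convexity the same holds for $f_j(x)$. Lemma~\ref{lem:tests} now gives
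\[
\frac1{400q}\le\E_W\left[\frac1L\sum_jf_j(x)\right]+2\delta\le\left(\frac\pi{\ln\Lambda}\right)^{2m}+\frac2{\log n}=O\big((\log n)^{-2m/(2m+1)}\big).\qedhere
\]
\end{proof}

Security against $s$ breaches implies security against fewer. Theorems~\ref{thm:two}, \ref{thm:upper}, and~\ref{thm:lower} thus give the optimal overhead for every constant $s$ when $B\ge\log^2n$.

\subsection{Lower Bound for Visible Overwrites}\label{sec:visible}
Say that \emph{overwrites are visible} if the view also tells, for any two of its snapshots, which cells changed at some moment between them. This holds if the server keeps a modification counter for each cell. It also holds in the original model for any scheme that never returns a cell to an earlier value, such as one that stores a fresh nonce with every write.

The adversary can now test whether a cell last changed after a given time. The indicator of an epoch is the difference of two such tests. Security controls the expectation of each separately, so the two tests never have to be run together.

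\begin{theorem}\label{thm:visible}
Let $\delta\le1/\log n$. If overwrites are visible, every RAM scheme that is $\delta$-secure against two breaches has overhead $\Omega(\log n)$.
\end{theorem}
\begin{proof}
Take $L=2$. Again we may assume~\eqref{eq:small}. The intervals
\[
J_h=I_{h,1}=(T-1-2^{h+1},\,T-1-2^h],\qquad h\in\cH,
\]
are disjoint, and by~\eqref{eq:avg} the average of $\rho(J_h)$ is at most $1/(12C)$.

Let $Y$ be the last operation before $T$ in which the sampled cell changed, with $Y=0$ if there is no such cell or operation. Apply Lemma~\ref{lem:new} to $J_h$ with $A=\{\min J_h-1\}$. A new cell changed during $J_h$ and was not probed between $J_h$ and operation $T$. Therefore
\[
\frac1{|\cH|}\sum_{h\in\cH}\P_{W_{J_h}}[Y\in J_h]\ge\frac B{4Q}\ge\frac1{400q}.
\]
For each $t<T$, the event $Y>t$ can be tested with one breach at time $t$ and one that watches operation $T$. Applying security at each endpoint of $J_h$ gives $\P_{W_{J_h}}[Y\in J_h]\le\P_W[Y\in J_h]+2\delta$. The events $Y\in J_h$ are disjoint, so
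\[
\frac1{400q}\le\frac1{|\cH|}+2\delta=O\left(\frac1{\log n}\right).\qedhere
\]
\end{proof}

\begin{thebibliography}{99}
\bibitem{AKM19} G. Amjad, S. Kamara, and T. Moataz. Breach-resistant structured encryption. \emph{Proceedings on Privacy Enhancing Technologies}, 2019.
\bibitem{AKL+20} G. Asharov, I. Komargodski, W.-K. Lin, K. Nayak, E. Peserico, and E. Shi. OptORAMa: Optimal oblivious RAM. In \emph{EUROCRYPT}, 2020.
\bibitem{BS80} J. L. Bentley and J. B. Saxe. Decomposable searching problems I: Static-to-dynamic transformation. \emph{Journal of Algorithms}, 1980.
\bibitem{BMNO14} E.-O. Blass, T. Mayberry, G. Noubir, and K. Onarlioglu. Toward robust hidden volumes using write-only oblivious RAM. In \emph{CCS}, 2014.
\bibitem{BIVW16} A. Bogdanov, Y. Ishai, E. Viola, and C. Williamson. Bounded indistinguishability and the complexity of recovering secrets. In \emph{CRYPTO}, 2016.
\bibitem{DGG22} Y. Du, D. Genkin, and P. Grubbs. Snapshot-oblivious RAMs: Sub-logarithmic efficiency for short transcripts. In \emph{CRYPTO}, 2022. Cryptology ePrint 2022/858.
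\bibitem{FGGS99} E. Farhi, J. Goldstone, S. Gutmann, and M. Sipser. Invariant quantum algorithms for insertion into an ordered list. arXiv:quant-ph/9901059, 1999.
\bibitem{FS89} M. Fredman and M. Saks. The cell probe complexity of dynamic data structures. In \emph{STOC}, 1989.
\bibitem{GO96} O. Goldreich and R. Ostrovsky. Software protection and simulation on oblivious RAMs. \emph{Journal of the ACM}, 1996.
\bibitem{GM11} M. T. Goodrich and M. Mitzenmacher. Privacy-preserving access of outsourced data via oblivious RAM simulation. In \emph{ICALP}, 2011. arXiv:1007.1259.
\bibitem{LN18} K. G. Larsen and J. B. Nielsen. Yes, there is an oblivious RAM lower bound! In \emph{CRYPTO}, 2018.
\bibitem{PD06} M. P\u{a}tra\c{s}cu and E. D. Demaine. Logarithmic lower bounds in the cell-probe model. \emph{SIAM Journal on Computing}, 2006.
\bibitem{PY23} G. Persiano and K. Yeo. Limits of breach-resistant and snapshot-oblivious RAMs. In \emph{CRYPTO}, 2023. Cryptology ePrint 2023/811.
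\bibitem{RACM17} D. S. Roche, A. Aviv, S. G. Choi, and T. Mayberry. Deterministic, stash-free write-only ORAM. In \emph{CCS}, 2017.
\bibitem{SDS+18} E. Stefanov, M. van Dijk, E. Shi, T.-H. H. Chan, C. Fletcher, L. Ren, X. Yu, and S. Devadas. Path ORAM: An extremely simple oblivious RAM protocol. \emph{Journal of the ACM}, 2018.
\end{thebibliography}
\end{document}
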